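\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assump}[theorem]{Assumptions}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\one}{\mathbf 1}

\title[A Kesten--Stigum theorem for percolation clusters]{A Kesten--Stigum theorem for percolation clusters throughout the non-uniqueness phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the intrinsic ball $B_n$ of Bernoulli bond percolation on a unimodular transitive graph, such as a Cayley graph, at any parameter with infinitely many infinite clusters. We first show that its expected volume is comparable to $\rho^n$ for some $\rho>1$. Hutchcroft proved this when the connectivity matrix is bounded on $\ell^2$, a condition which in general covers only part of the non-uniqueness phase. We then show that $\rho^{-n}|B_n|$ converges in $L^2$ and almost surely, and that the limit is positive exactly when the cluster is infinite. The empirical distribution of the configuration seen from the vertices of $B_n$ also converges, and we identify its limit. The proof starts from a many-to-two estimate which needs no knowledge of the subexponential corrections to the mean, an idea taken from work of Jonckheere and Saglietti on branching Markov processes.
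\end{abstract}

\maketitle

\section{Introduction}

\subsection{State of the art and motivation}

On a regular tree, the percolation cluster of a vertex is a Galton--Watson tree, apart from the offspring law of the root. The theorem of Kesten and Stigum \cite{KS} then says that the number of cluster vertices at distance $n$, divided by its mean, converges to a limit which is positive whenever the cluster is infinite.

Following Benjamini and Schramm \cite{BS96}, much work has gone into finding which features of the tree persist on other nonamenable transitive graphs. The natural range for this comparison is the \emph{non-uniqueness phase}, in which there are infinitely many infinite clusters. It contains the interval between the critical parameter $p_c$ and the uniqueness threshold $p_u$. Clusters in this phase have infinitely many ends, but they have no branching property. Different parts of a cluster compete for the same vertices and can merge after an arbitrarily long time. In particular, there is no evident martingale, and it is not even clear that the mean volume of a ball grows regularly.

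The strongest result on this problem that we know of is due to Hutchcroft \cite{Hgrowth}. He proved that the almost sure exponential growth rate of an infinite cluster equals the growth rate of the mean. He also proved that growth is \emph{purely exponential}, meaning that the subexponential corrections are bounded, when $p_c<p<p_{2\to2}$. Here $p_{2\to2}$ is the threshold for the matrix of connection probabilities to be bounded on $\ell^2$, see \cite{HL2}. One always has $p_{2\to2}\le p_u$, and the inequality can be strict. This leaves two questions.
\begin{enumerate}
\item[1.] Is growth purely exponential in the whole non-uniqueness phase?
\item[2.] Does the normalized volume have a limit, as it does on the tree?
\end{enumerate}
To our knowledge both have remained open, the second one even for the mean volume and under the $\ell^2$ condition.

\subsection*{Contribution}
We answer both questions affirmatively for every unimodular transitive graph. Non-uniqueness is the only assumption on $p$. We need no rate of decay for connection probabilities, and the results hold at $p_u$ itself whenever uniqueness fails there.

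Our starting point is the approach of Jonckheere and Saglietti \cite{JS} to branching Markov processes whose mean carries a subexponential correction. They split the second moment of the population according to the time at which two lineages separate. The correction then enters only through ratios of its values, and late separations are negligible. Consequently the early history of the process determines the normalized population, although the latter is not a martingale.

In \cite{JS} the ratios are controlled by an assumption of regular variation. For percolation nothing of the kind is known in advance. However, at a radius where the correction sets a new record, the relevant ratios are at most one. This gives a second moment bound at such radii, which allows us to glue two distinct clusters and to deduce that the correction is bounded. The estimate on late separations then makes the normalized volumes precompact in $L^2$. We identify the limit points by following a spine through the edges which split a cluster into two infinite parts. Almost sure convergence comes from a first moment estimate which is uniform over all explored regions.

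Section \ref{sec:results} gives the setting and the statements, and Section \ref{sec:ex} gives examples. Section \ref{sec:mtf} contains the moment bounds. The three theorems are proved in Sections \ref{sec:p1}, \ref{sec:p2} and \ref{sec:p3}, and Section \ref{sec:end} lists what remains open.

\section{Preliminaries and main results}\label{sec:results}

\subsection{Preliminaries}

Let $G=(V,E)$ be an infinite, connected, locally finite simple graph with a fixed vertex $o$. Under $P$, each edge belongs to the set $\omega$ of open edges independently with probability $p\in(0,1)$. We write $K(x)$ for the open cluster of $x$ and $d$ for the graph distance in $\omega$, and we set
$$
B_n(x):=\{y:d(x,y)\le n\},\qquad S_n(x):=\{y:d(x,y)=n\}.
$$
Both sets are empty if $n<0$. We omit $x$ when $x=o$, and we write $B_n(x;\omega')$, and so on, when another configuration is used. Put $b_n:=\E|B_n|$ and $s_n:=\E|S_n|$.

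\begin{assump}\label{ass}
The following hold throughout the paper.
\begin{enumerate}
\item[A1.] A closed unimodular group $\Gamma$ of automorphisms of $G$ acts transitively on $V$.
\item[A2.] Almost surely, $\omega$ has infinitely many infinite clusters.
\end{enumerate}
\end{assump}

We denote the degree of $G$ by $D$, and \emph{invariant} always refers to the diagonal action of $\Gamma$. Constants $c,C$ may depend on $G$, $p$ and the function $F$ introduced below.

Besides the Harris, van den Berg--Kesten (BK) and Efron--Stein inequalities, we use the following known facts. The first two can be found in \cite[Chapters 7 and 8]{LP}.
\begin{enumerate}
\item[F1.] \emph{Mass transport.} If $f(\omega,x,y)\ge0$ is measurable and invariant, then $\E\sum_yf(\omega,o,y)=\E\sum_yf(\omega,y,o)$.
\item[F2.] \emph{Finite energy.} Resetting finitely many given edges to given states produces a configuration whose law has bounded density with respect to $P$. The image of an event $A$ under opening $l$ given edges has probability at least $p^lP(A)$.
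\item[F3.] \emph{Indistinguishability} \cite[Theorem 3.3]{LS}, combined with ergodicity. A measurable invariant property of clusters holds either almost surely for all infinite clusters, or almost surely for none.
\item[F4.] \emph{Absence of long-range order} \cite[Theorem 4.1]{LS}. Under (A2), the function $\tau(x,y):=P(y\in K(x))$ has infimum zero.
\item[F5.] \emph{Expansion} \cite[Theorem 3.1]{BLS}. Under (A2), almost surely $\omega$ contains a nonempty subgraph with positive isoperimetric constant. In particular, $\liminf_n b_n^{1/n}>1$.
\end{enumerate}

\subsection{The Kesten--Stigum theorem in $L^2$}

The sequence $(b_n)$ is submultiplicative, see \eqref{eq:sub}. Together with (F5), this gives
$$
\rho:=\lim_{n\to\infty}b_n^{1/n}=\inf_{n\ge1}b_n^{1/n}>1 .
$$
Our first theorem answers Question 1.

\begin{theorem}\label{th:pure}
There is $C<\infty$ such that for all $n\ge0$
$$
\rho^n\le\E|B_n|\le C\rho^n\qquad\text{and}\qquad\E\big(|B_n|^2\big)\le C\rho^{2n}.
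$$
\end{theorem}

The configuration seen from a vertex plays the role of the type of a particle, so we count vertices with weights.

\begin{definition}
A \emph{characteristic} is a measurable invariant function $F:\{0,1\}^E\times V\to\R$. It is \emph{local} if $F(\cdot,o)$ depends on finitely many edges. For $n\in\Z$ we set
$$
Z_n^F(x):=\rho^{-n}\sum_{y\in B_n(x)}F(\omega,y),\qquad Z_n(x):=\rho^{-n}|B_n(x)|.
$$
\end{definition}

\begin{theorem}\label{th:L2}
There is a random variable $W\ge0$, with $\E(W)\ge1$, such that:
\begin{enumerate}
\item[i.] $Z_n\to W$ in $L^2$. In particular, $\E|B_n|\sim\E(W)\rho^n$.
\item[ii.] Almost surely, $W>0$ if and only if $K(o)$ is infinite.
\item[iii.] For every local characteristic $F$,
$$
Z_n^F\overset{L^2}{\longrightarrow}\nu(F)W,\qquad\text{where}\quad\nu(F):=\frac{\E(F(\omega,o)W)}{\E(W)} .
$$
The same convergence holds in $L^1$ for every characteristic with $F(\cdot,o)\in L^2$.
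\end{enumerate}
\end{theorem}

Thus a typical vertex of a large ball sees percolation biased by $W$.

\subsection{Almost sure convergence}

Theorem \ref{th:L2} comes with no rate, so the next result needs a separate argument. It completes the answer to Question 2.

\begin{theorem}\label{th:as}
For every local characteristic $F$, we have $Z_n^F\to\nu(F)W$ almost surely. In particular, $\rho^{-n}|B_n|\to W$ almost surely.
\end{theorem}

Taking differences and quotients gives the following statement for spheres.

\begin{corollary}
We have $\rho^{-n}|S_n|\to(1-\rho^{-1})W$ almost surely and in $L^2$. Almost surely on the event that $K(o)$ is infinite, for every local characteristic $F$,
$$
\frac{|S_{n+1}|}{|S_n|}\longrightarrow\rho\qquad\text{and}\qquad\frac1{|S_n|}\sum_{y\in S_n}F(\omega,y)\longrightarrow\nu(F).
$$
\end{corollary}

\subsection{Comparison with previous results}

\begin{enumerate}
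\item[i.] For unimodular transitive graphs, Theorem \ref{th:pure} removes the $\ell^2$ condition from the result of \cite{Hgrowth}, and Theorems \ref{th:L2} and \ref{th:as} replace bounds by limits. That paper also treats quasi-transitive and nonunimodular graphs, and gives estimates which are uniform as $p\downarrow p_c$. We obtain neither extension.
\item[ii.] The theorems of \cite{JS} do not apply here, since they assume independent lineages, a given eigenfunction and first moment asymptotics. We borrow their treatment of the second moment. The eigenfunction and the asymptotics of the mean have to be constructed.
\item[iii.] Purely exponential growth is known for non-elementary hyperbolic groups \cite{Co}, and more generally in the presence of contracting elements \cite{Ya}, where geodesics can be concatenated. In our setting the geometry of $G$ provides no such operation, and non-uniqueness takes its place.
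\end{enumerate}

Several other ideas are borrowed. Exploration of intrinsic balls is used as in \cite{KN,Hgrowth}, Lemma \ref{lem:mt2} is a tree-graph inequality in the sense of \cite{AN}, and our surgeries are of the type used in \cite{BK}. Section \ref{sec:I} adapts the construction of Patterson and Sullivan \cite{Pa,Su}, and the measure $\pi$ defined there corresponds to the Bowen--Margulis measure in orbit counting \cite{Ro}. The monotone quantity of Section \ref{sec:II} is a generalized relative entropy \cite{MMP}. The last step of Section \ref{sec:p3} follows a standard scheme for strong laws, see \cite{AH}.

\section{Examples and applications}\label{sec:ex}

Every Cayley graph satisfies (A1), so only (A2) needs to be checked. Every finitely generated nonamenable group has a Cayley graph with $p_c<p_u$ \cite{PS,Th}.

\subsection{Graphs with infinitely many ends}
For Cayley graphs with infinitely many ends one has $p_u=1$ \cite{BS96}, so our results hold for all $p\in(p_c,1)$. For the regular tree $\T$ of degree $k\ge3$ they reduce to the classical theorem. Even there, the $\ell^2$ condition holds only for $p<(k-1)^{-1/2}$. For $\Z^2*\Z$ with $p$ close to one, clusters contain infinite pieces which no single edge disconnects, and the proofs must allow for these.

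\subsection{Hyperbolic groups}
Every Cayley graph of a non-elementary hyperbolic group has $p_c<p_u$ \cite{Hhyp}. Our results cover the whole interval $(p_c,p_u)$.

\subsection{Products with a tree}
For $\T\times\Z^m$ and $\T\times\T$ one has $p_c<p_u$ \cite{Hnon}, and there is no unique infinite cluster at $p_u$ \cite{Pe}. Our results therefore hold on $(p_c,p_u]$. Balls in $\T\times\T$ have volume of order $n(k-1)^n$, so the conclusion of Theorem \ref{th:pure} fails for this graph at $p=1$.

\subsection{Periodic examples}
Convergence is more fragile than purely exponential growth. In the usual Cayley graph of $\Z_2*\Z_3$, the spheres have sizes $1,3,4,6,8,12,\dots$, so there is no limit at $p=1$, although there is one for each $p\in(p_c,1)$. On the tree whose degrees alternate between $3$ and $4$, the ratio $s_{n+1}/s_n$ alternates between $2p$ and $3p$ for $n\ge1$. Hence Theorem \ref{th:L2} does not extend as stated to quasi-transitive graphs.

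\section{The many-to-few lemmas}\label{sec:mtf}

Let $\mathcal E_k$ be the set of edges of $G$ with an endpoint in $B_{k-1}$. Let $\F_k$ be the $\sigma$-algebra generated by $\mathcal E_k$ and the states of its edges. These $\sigma$-algebras are finite and increasing, and $B_k$ and $S_k$ are $\F_k$-measurable. Let $\omega^{(k)}$ agree with $\omega$ outside $\mathcal E_k$, and with an independent copy of $\omega$ on $\mathcal E_k$.

\begin{lemma}[Many-to-one]\label{lem:mt1}
The configuration $\omega^{(k)}$ has law $P$ and is independent of $\F_k$. Every $\omega$-open path avoiding $B_{k-1}$ is open in $\omega^{(k)}$. For every characteristic $g\ge0$,
$$
\E\sum_{x\in S_k}g(\omega^{(k)},x)=s_k\,\E\big(g(\omega,o)\big).
$$
\end{lemma}

\begin{proof}
Each atom of $\F_k$ is the cylinder event prescribing the states of the edges in the corresponding set $\mathcal E_k$. Conditioning on it leaves the law of the other edges unchanged. This gives the first claim, and the third follows by transitivity. The second holds because such a path uses no edge of $\mathcal E_k$.
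\end{proof}

A geodesic from $o$ avoids $B_{k-1}$ after reaching $S_k$. Hence $B_{k+n}\subseteq B_{k-1}\cup\bigcup_{x\in S_k}B_n(x;\omega^{(k)})$, and
\begin{equation}\label{eq:sub}
b_{k+n}\le b_{k-1}+s_kb_n\le b_kb_n .
\end{equation}

\begin{lemma}[Many-to-two]\label{lem:mt2}
For all $n\ge0$, we have $\E(|B_n|^2)\le\sum_{k=0}^ns_k\,b_{n-k}^2$.
\end{lemma}

\begin{proof}
Fix a breadth-first spanning tree of $B_n$. Given $y,z\in B_n$, let $x\in S_k$ be their last common ancestor. Then $x$ is joined to $y$ and to $z$ by edge-disjoint $\omega^{(k)}$-open paths of length at most $n-k$. Apply Lemma \ref{lem:mt1} with $g$ the number of pairs $(y,z)$ joined to $x$ in this way. The BK inequality gives $\E(g)\le b_{n-k}^2$.
\end{proof}

We also need notation for edges. An oriented edge $e$ has tail $e^-$, head $e^+$ and reversal $\bar e$. We define $K(e)$, $B_n(e)$ and $S_n(e)$ as the cluster, ball and sphere of $e^+$ in $\omega\setminus\{e\}$. We call $e$ a \emph{bridge} if it is open and $e^-\notin K(e)$, and we then say that it \emph{points away from} the vertices of $K(\bar e)$. For an invariant function $g(\omega,e)$, put
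$$
\langle g(e)\rangle:=\E\sum_{e:\,e^-=o}g(\omega,e).
$$
Assigning each oriented edge to its tail in (F1) gives, for nonnegative invariant functions,
\begin{equation}\label{eq:mtp}
\Big\langle\sum_{x}f(x,e)\Big\rangle=\E\sum_ef(o,e),\qquad
\Big\langle\sum_{e'}f(e,e')\Big\rangle=\Big\langle\sum_{e'}f(e',e)\Big\rangle .
\end{equation}

\section{Proof of Theorem \ref{th:pure}}\label{sec:p1}

Put $u_n:=\rho^{-n}b_n\ge1$ and $u_n^*:=\max_{k\le n}u_k$, so that $\log u_n^*=o(n)$. We will find constants $c>0$ and $m_0$ such that
\begin{equation}\label{eq:square}
u^*_{2n+m_0}\ge c\,(u_n^*)^2\qquad\text{for all }n\ge0.
\end{equation}
Iteration gives $c\,u^*_{2^k(n+m_0)}\ge(c\,u_n^*)^{2^k}$, which forces $u_n^*\le1/c$. This is the first claim of the theorem, and the second then follows from Lemma \ref{lem:mt2}.

Since $u^*$ is nondecreasing, it suffices to prove \eqref{eq:square} when $u_n=u_n^*$. For such $n$ we have $b_{n-k}\le\rho^{-k}b_n$, and Lemma \ref{lem:mt2} yields
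$$
\E(|B_n|^2)\le\Phi\,b_n^2,\qquad\Phi:=\sum_{k\ge0}s_k\rho^{-2k}<\infty .
$$
By the Paley--Zygmund inequality, $A(x):=\{|B_n(x)|\ge b_n/2\}$ has probability at least $a:=1/(4\Phi)$.

We now make some choices which do not depend on $n$. The function $-\log\tau$ satisfies the triangle inequality by the Harris inequality, and it is unbounded by (F4). So we can choose $N:=\lceil2/a\rceil$ vertices $x_1,\dots,x_N$ with $\tau(x_i,x_j)\le a^2/4$ for $i\ne j$. Join each pair by a self-avoiding path in $G$, and let $L$ bound the lengths of these paths. Choose $L'$ so that, with probability at least $1-a^2/8$, any two vertices on these paths which lie in the same cluster are within $d$-distance $L'$.

The variable $X:=\sum_i\one_{A(x_i)}$ has mean at least $Na\ge2$, so $\E(X(X-1))\ge N^2a^2/2$. Hence $P(A(x_i)\cap A(x_j))\ge a^2/2$ for some $i\ne j$. With probability at least $a^2/8$, both of these events occur, the clusters $K(x_i)$ and $K(x_j)$ are different, and the event defining $L'$ holds.

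On this event, follow the chosen path from $x_i$ to $x_j$. Let $w$ be its first vertex in $K(x_j)$, and let $v$ be the last vertex before $w$ in $K(x_i)$. Open the segment from $v$ to $w$, call the result $\omega'$, and let $e$ be the first edge of the segment. No other edge of the segment touches $K(x_i)$, so $e$ is a bridge of $\omega'$. With $m:=n+L+L'$,
$$
B_m(\bar e;\omega')\supseteq B_n(x_i),\qquad B_m(e;\omega')\supseteq B_n(x_j).
$$
There are at most $L^2$ possible segments. Selecting the most likely one, and using (F2) and transitivity, we get
\begin{equation}\label{eq:low}
\big\langle\one_{\{e\text{ bridge}\}}|B_m(\bar e)|\,|B_m(e)|\big\rangle\ge\frac{p^La^2}{32L^2}\,b_n^2 .
\end{equation}

For the opposite bound, let $e$ range over the bridges with $o\in S_k(\bar e)$. The sets $S_l(e)$ are then disjoint subsets of $S_{k+l+1}$. By \eqref{eq:mtp},
$$
\big\langle\one_{\{e\text{ bridge}\}}|S_k(\bar e)|\,|S_l(e)|\big\rangle\le s_{k+l+1}\le\rho^{k+l+1}u^*_{2m+1}\qquad(k,l\le m).
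$$
Summing over $k$ and $l$ bounds the left-hand side of \eqref{eq:low} by $C\rho^{2n}u^*_{2m+1}$. This proves \eqref{eq:square} with $m_0=2(L+L')+1$. \qed

\section{Proof of Theorem \ref{th:L2}}\label{sec:p2}

Fix a local characteristic $F$. It is bounded, so by linearity we may assume $0\le F\le1$. For an oriented edge we write $Z_n^F(e):=\rho^{-n}\sum_{y\in B_n(e)}F(\omega,y)$. After two preliminary lemmas, the proof has four parts.
\begin{enumerate}
\item[I.] We construct an eigenfunction and a stationary spine.
\item[II.] We show that a limit point of $(Z_n^F(e))_n$, divided by the eigenfunction, only undergoes a time shift as $e$ moves along the spine.
\item[III.] We rule out oscillating limit points.
\item[IV.] We identify the limit and pass from edges to vertices.
\end{enumerate}

\subsection{Preliminary lemmas}

The first lemma says that late separations do not contribute to the fluctuations.

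\begin{lemma}\label{lem:var}
For $0\le k\le n$,
\begin{equation}\label{eq:var}
\E\Big(\big(Z_n^F-\E(Z_n^F|\F_k)\big)^2\Big)\le C\rho^{-k}.
\end{equation}
The sequences $(Z_n^F)_n$ and $(Z_n^F(e))_n$, for any fixed $e$, are precompact in $L^2$.
\end{lemma}

\begin{proof}
Put $Y:=\rho^nZ_n^F$. The Efron--Stein inequality, applied given $\F_k$, shows that
$$
\E\big(\operatorname{Var}(Y|\F_k)\big)\le\E\sum_{e\notin\mathcal E_k}\big(Y(\omega)-Y(\omega\setminus\{e\})\big)^2\le2\,\E\sum_{e\notin\mathcal E_k}\big(|A_e|^2+N_e^2\big).
$$
Here $A_e:=B_n\setminus B_n(o;\omega\setminus\{e\})$, and $N_e$ counts the $y\in B_n$ for which $F(\cdot,y)$ depends on $e$. Locality gives $\sum_eN_e^2\le C|B_n|$.

If $y\in A_e$, every geodesic from $o$ to $y$ uses $e$. The endpoint $x$ of $e$ nearer to $o$ then lies in $S_j$ for some $k\le j<n$, and $A_e\subseteq B_{n-j}(x;\omega^{(j)})$. By Lemma \ref{lem:mt1} and Theorem \ref{th:pure},
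$$
\E\big(\operatorname{Var}(Y|\F_k)\big)\le2D\sum_{j=k}^{n}s_j\,\E(|B_{n-j}|^2)+Cb_n\le C\rho^{2n-k}.
$$
This is \eqref{eq:var}. It places $(Z_n^F)_{n\ge k}$ within distance $C\rho^{-k/2}$ of a bounded subset of the finite-dimensional space $L^2(\F_k)$, so the sequence is precompact. Finally, $Z_n^F(e)=Z_n^F(e^+;\omega\setminus\{e\})+O(\rho^{-n})$, and (F2) gives the claim for edges.
\end{proof}

A \emph{cut} is an oriented bridge $e$ with both $K(e)$ and $K(\bar e)$ infinite. The components left after removing all cuts are called \emph{blocks}. The blocks of a cluster, joined by its cuts, form a tree which need not be locally finite.

For cuts $e$ and $e'$ we write $e\to e'$, and call $e'$ a \emph{successor} of $e$, if $e'\ne\bar e$ and the tail of $e'$ lies in the block of $e^+$. We then put $\ell=\ell(e,e'):=d(e^+,e'^+)\ge1$. Note that $e\to e'$ if and only if $\bar e'\to\bar e$, with the same $\ell$. Let $\Pi_1(x)$ be the set of cuts with tail in the block of $x$, and let $\Pi_{t+1}(x)$ be the set of successors of elements of $\Pi_t(x)$. The sets $\Pi_t(x)$ partition the cuts pointing away from $x$. For fixed $t$, the sets $K(e)$ with $e\in\Pi_t(x)$ are disjoint.

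\begin{lemma}\label{lem:cuts}
Almost surely, every infinite cluster contains a cut.
\end{lemma}

\begin{proof}
By (A2), some two vertices lie in distinct infinite clusters with positive probability. Opening a segment between these clusters, as in Section \ref{sec:p1}, creates a cut. Now apply (F2) and (F3).
\end{proof}

\subsection{Part I}\label{sec:I}

For $\theta\in(0,1)$ define
$$
h_\theta(x):=(1-\theta)\sum_{y\in K(x)}(\theta/\rho)^{d(x,y)}=(1-\theta/\rho)\sum_{n\ge0}(1-\theta)\theta^nZ_n(x).
$$
The closed convex hull of a compact subset of $L^2$ is compact. By Lemma \ref{lem:var}, we can therefore fix $\theta_i\uparrow1$ along which $h_{\theta_i}(o)$ converges in $L^2$ and almost surely. Set $h(x):=\liminf_ih_{\theta_i}(x)$. We define $h_\theta(e)$ and $h(e)$ as the values at $e^+$ in $\omega\setminus\{e\}$.

We have $1-\rho^{-1}\le\E(h(o))<\infty$, and $h$ vanishes on finite clusters. Since $h(y)\ge\rho^{-d(x,y)}h(x)$ for $y\in K(x)$, positivity of $h$ is a property of the cluster. By (F3), almost surely $0<h<\infty$ on all infinite clusters. By (F2), almost surely $0<h(e)<\infty$ for every cut $e$.

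\begin{lemma}\label{lem:h}
Almost surely, every cut $e$ satisfies
\begin{equation}\label{eq:harm}
h(e)=\sum_{e':\,e\to e'}\rho^{-\ell(e,e')}h(e').
\end{equation}
In particular, every cut has a successor.
\end{lemma}

\begin{proof}
The sets $K(e')$ with $e\to e'$ are disjoint subsets of $K(e)$, so $h_\theta(e)\ge\sum_{e'}(\theta/\rho)^\ell h_\theta(e')$. By Fatou's lemma, the left-hand side of \eqref{eq:harm} exceeds the right-hand side by some $\delta(e)\ge0$. In the same way,
\begin{equation}\label{eq:H}
h(o)\ge H:=\sum_{e\in\Pi_1(o)}\rho^{-d(o,e^+)}h(e).
\end{equation}
Iterating gives $h(o)\ge\sum_e\rho^{-d(o,e^+)}\delta(e)$, where $e$ ranges over all cuts pointing away from $o$. By \eqref{eq:mtp},
$$
\Big\langle\one_{\{e\text{ cut}\}}\,\delta(e)\sum_{x\in K(\bar e)}\rho^{-1-d(x,e^-)}\Big\rangle\le\E(h(o))<\infty .
$$
The inner series diverges, because its convergence would give $h(\bar e)=0$. Hence $\delta(e)=0$ almost surely.
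\end{proof}

Thus $Q(e,e'):=\rho^{-\ell}h(e')/h(e)$ is a transition probability, positive on every successor. It describes the spine. For an invariant function $g(\omega,e,e')$ put
$$
\pi(g):=\Big\langle\one_{\{e\text{ cut}\}}\,h(\bar e)h(e)\sum_{e':\,e\to e'}Q(e,e')\,g(e,e')\Big\rangle .
$$

\begin{lemma}\label{lem:pi}
We have $0<\pi(1)\le\pi(\ell)<\infty$. Moreover, $\pi(g(e))=\pi(g(e'))$ for every invariant function $g\ge0$ of one edge.
\end{lemma}

\begin{proof}
By \eqref{eq:mtp}, $\pi(g(e'))$ is the average over cuts $e'$ of
$$
g(e')h(e')\sum_{e:\,e\to e'}\rho^{-\ell}h(\bar e)=g(e')h(e')h(\bar e'),
$$
where we applied \eqref{eq:harm} to $\bar e'$. This proves the second claim. Lemma \ref{lem:cuts} gives $\pi(1)>0$.

If $e\to e'$, $x\in K(\bar e)$ and $y\in K(e')$, then $d(x,y)=d(x,e^-)+1+\ell+d(e'^+,y)$. For fixed $x$ and $y$, such pairs $(e,e')$ are consecutive cuts on a geodesic, so their lengths $\ell$ add up to at most $d(x,y)$. By \eqref{eq:mtp} and Theorem \ref{th:pure},
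$$
\Big\langle\one_{\{e\text{ cut}\}}\sum_{e':\,e\to e'}\ell\,(\theta/\rho)^{\ell+1}h_\theta(\bar e)h_\theta(e')\Big\rangle\le(1-\theta)^2\sum_{n\ge0}n(\theta/\rho)^ns_n\le C .
$$
Fatou's lemma now gives $\pi(\ell)<\infty$.
\end{proof}

\subsection{Part II}\label{sec:II}

For a cut $e$ put $\phi_n(e):=Z_n^F(e)/h(e)$. Since $F\ge0$ and the sets $B_{n-\ell}(e')$ are disjoint subsets of $B_n(e)$,
\begin{equation}\label{eq:super}
\phi_n(e)\ge\sum_{e':\,e\to e'}Q(e,e')\,\phi_{n-\ell}(e').
\end{equation}
Let $\Psi(t):=t/(1+t)$, which is bounded, strictly increasing and strictly concave on $[0,\infty)$. Define
$$
J_n:=\pi\Big(\sum_{i=0}^{\ell-1}\Psi\big(\phi_{n-i}(e')\big)\Big)\le\pi(\ell).
$$
By Lemma \ref{lem:pi},
\begin{equation}\label{eq:incr}
J_n-J_{n-1}=\Big\langle\one_{\{e\text{ cut}\}}\,h(\bar e)h(e)\Big[\Psi(\phi_n(e))-\sum_{e'}Q(e,e')\Psi(\phi_{n-\ell}(e'))\Big]\Big\rangle .
\end{equation}
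The square bracket is nonnegative by \eqref{eq:super} and Jensen's inequality. Hence $J_n$ increases to a finite limit $J_\infty$.

By Lemma \ref{lem:var} and a diagonal argument, every sequence of integers tending to infinity has a subsequence $(n_i)$ along which $Z^F_{n_i+j}(e)$ converges almost surely to a finite limit, for all $j\in\Z$ and all $e$. Fix such a subsequence and put
$$
\varphi_j(e):=\liminf_{i\to\infty}\phi_{n_i+j}(e),\qquad\varphi(e):=(\varphi_j(e))_{j\in\Z}.
$$
Fatou's lemma and Jensen's inequality give
$$
\Psi(\varphi_j(e))\ge\Psi\Big(\sum_{e'}Q(e,e')\varphi_{j-\ell}(e')\Big)\ge\sum_{e'}Q(e,e')\Psi(\varphi_{j-\ell}(e')).
$$
The increments \eqref{eq:incr} tend to zero, so by dominated convergence the outer terms agree almost surely. By strict monotonicity and strict concavity, $\varphi_{j-\ell}(e')=\varphi_j(e)$ for every successor $e'$. In terms of the shift $(\sigma\alpha)_j:=\alpha_{j-1}$, this says that almost surely
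\begin{equation}\label{eq:rigid}
\varphi(e)=\sigma^{\ell(e,e')}\varphi(e')\qquad\text{whenever }e\to e'.
\end{equation}

\subsection{Part III}

Relation \eqref{eq:rigid} still allows oscillations like those in Section \ref{sec:ex}. We now exclude them, using transitivity and $p<1$.

\begin{proposition}\label{prop:aper}
There is a deterministic $c\ge0$ such that, almost surely, $\varphi_j(e)=c$ for every cut $e$ and every $j\in\Z$.
\end{proposition}

\begin{proof}
By (F2), we may assume that (A2), Lemma \ref{lem:cuts}, Lemma \ref{lem:h}, the positivity and finiteness of $h$ on cuts, and \eqref{eq:rigid} hold for $\omega$ and for all its finite modifications. If $e$ is a cut in two such configurations and the graph $K(e)$ is the same in both, then so is $\varphi(e)$. Indeed, $h(e)$ is unchanged and $Z_n^F(e)$ changes by $O(\rho^{-n})$.

\emph{Step 1: rays and their values.} A \emph{ray} is an infinite self-avoiding path $R=(x_0,x_1,\dots)$ in $G$ which, from some point on, is an open geodesic crossing infinitely many cuts. We call such a final part a \emph{regular tail}. The initial part need not be open. By Lemmas \ref{lem:cuts} and \ref{lem:h}, every infinite cluster contains a ray, and every cut lies on a regular tail.

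The \emph{value} of $R$ is $\varphi(R):=\sigma^k\varphi(e)$, where $e=(x_{k-1},x_k)$ is any cut on a regular tail. By \eqref{eq:rigid} the choice of $e$ does not matter, and
\begin{equation}\label{eq:step}
\varphi(x_0,x_1,\dots)=\sigma\varphi(x_1,x_2,\dots).
\end{equation}
As $e$ runs through the cuts of a regular tail, the distance from the start of the tail to $K(e)$ tends to infinity. So $K(e)$ eventually avoids any given finite set.

It follows that rays and their values are unchanged by a finite modification $\omega'$ of $\omega$. To see this, note that a sufficiently distant cut $e$ of $R$ remains a bridge in $\omega'$, with the same $K(e)$. The $\omega'$-cluster containing these bridges has a cut $f$. Once $K(e)$ avoids the endpoints of $f$, the set $K(\bar e;\omega')$ contains one side of $f$, so $e$ is a cut of $\omega'$.

Kolmogorov's zero-one law therefore applies to the events about rays used below. (They are projections of Borel sets, or complements of such, and so are measurable for the completion of $P$.) By transitivity, if such a property almost surely holds at some vertex, then it almost surely holds at every vertex.

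\emph{Step 2: tripods.} A \emph{tripod} at $x$ consists of three rays $R_1,R_2,R_3$ from $x$ which are otherwise disjoint. We claim that they have the same value.

Choose a regular tail of each ray. On the tail of $R_i$, choose a cut $e_i$ so distant that $K(e_i)$ avoids the three initial parts, including the first vertices of the tails. An open path can enter $K(e_i)$ only through $e_i$. Thus $K(e_i)$ meets the tripod only in the part of $R_i$ after $e_i$. For $j\ne i$, the connected graph $K(e_j)$ does not contain $e_i$ and has a vertex outside $K(e_i)$, so it is disjoint from $K(e_i)$.

Now open the three segments from $x$ to the vertices $e_i^+$. Close every other edge which touches one of these segments at a vertex different from the $e_i^+$. The graphs $K(e_i)$ are unchanged, and all edges of the segments become cuts. Let $f$ be the first edge of $R_3$, oriented towards $x$. Relation \eqref{eq:rigid} in the new configuration gives $\varphi(R_1)=\varphi(f)=\varphi(R_2)$. The claim follows by symmetry.

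\emph{Step 3: two adjacent tripods.} A \emph{double tripod} consists of a self-avoiding path $I$ between distinct vertices $x$ and $y$, two rays from $x$ and two rays from $y$, where the five paths are disjoint except at their common endpoints.

To construct one, take $D+1$ rays in different clusters and a finite connected set $\Lambda\subseteq V$ meeting all of them. Attach to a spanning tree of $\Lambda$ the part of each ray after its last visit to $\Lambda$. The result is a tree with $D+1$ ends and degrees at most $D$. So the union of its bi-infinite paths has at least two vertices of degree at least three, and it contains a double tripod. In particular, some vertex carries a tripod. By Step 1, almost surely every vertex does.

Take a double tripod with $I$ as short as possible, and suppose that $I$ has an interior vertex. One of the three rays of a tripod at that vertex avoids both $x$ and $y$. Let $z$ be the last vertex of this ray on $I$, and let $R$ be its part from $z$ onwards.

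If $R$ meets one of the four rays of the double tripod, we may assume by symmetry that the first meeting is with a ray from $y$. In that case we redefine $R$ to follow that ray from the meeting point. In either case, $R$ avoids both rays from $x$ and at least one ray $R'$ from $y$. The two rays from $x$, the part of $I$ from $x$ to $z$, the ray $R$, and the ray which goes from $z$ along $I$ to $y$ and then follows $R'$ form a double tripod with a shorter middle path. This is a contradiction, so $I$ is a single edge.

Let $\alpha$ and $\beta$ be the values of the resulting tripods at $x$ and $y$. Step 2 and \eqref{eq:step} give $\alpha=\sigma\beta$ and $\beta=\sigma\alpha$. Hence $\sigma^2\alpha=\alpha$.

\emph{Step 4: every ray from $x$ has value $\alpha$.} Let $Y$ be a tripod at $x$ with value $\alpha$. For a vertex $v$ lying $k$ steps from $x$ along $Y$, put $\alpha(v):=\sigma^{-k}\alpha$. This is the value of the outward ray of $Y$ from $v$. We claim that if a self-avoiding path $\gamma$ of length $l\ge1$ meets $Y$ exactly in its endpoints $v$ and $w$, then
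\begin{equation}\label{eq:link}
\alpha(v)=\sigma^l\alpha(w).
\end{equation}
Since $\sigma^2\alpha=\alpha$, this statement is symmetric in $v$ and $w$.

Suppose that $v$ precedes $w$ on the same ray of $Y$. Replacing the part between them by $\gamma$ gives a tripod at $x$ with two rays unchanged, and Step 2 gives \eqref{eq:link}. Otherwise $v$ and $w$ lie on different rays and neither equals $x$. Then there is a tripod at $v$. Its rays are the outward ray from $v$, the path $\gamma$ followed by the outward ray from $w$, and the path back to $x$ followed by the third ray of $Y$. Again Step 2 gives \eqref{eq:link}.

Let $R=(x_0,x_1,\dots)$ be any ray from $x$. Applying \eqref{eq:link} between its successive visits to $Y$ gives $\alpha=\sigma^k\alpha(x_k)$ whenever $x_k\in Y$. It therefore suffices to find one such $k$ with $\varphi(x_k,x_{k+1},\dots)=\alpha(x_k)$.

If there is a last visit $x_k$, replace an outward ray of $Y$ from $x_k$ by $(x_k,x_{k+1},\dots)$ and use Step 2. If there is none, $R$ meets some ray of $Y$ infinitely often. It then enters $K(e)$ for every sufficiently distant cut $e$ of that ray, and it must do so by crossing $e$. For $x_k=e^+$, both values equal $\varphi(e)$.

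\emph{Step 5: conclusion.} By Steps 1 and 4, almost surely all rays from any given vertex have a common value. This value is unchanged by finite modifications, so it is deterministic. By transitivity it does not depend on the vertex. By \eqref{eq:step} it is fixed by $\sigma$, so it is a constant sequence. Since every cut lies on a regular tail, the proposition follows.
\end{proof}

\subsection{Part IV}

By Proposition \ref{prop:aper} and dominated convergence, $J_\infty=\lim_iJ_{n_i}=\Psi(c)\pi(\ell)$. Therefore $c=c_F$ does not depend on the subsequence. By precompactness, for each oriented edge $e$,
\begin{equation}\label{eq:edge}
\one_{\{e\text{ cut}\}}\big(Z_n^F(e)-c_Fh(e)\big)\overset{L^2}{\longrightarrow}0 .
\end{equation}

We next show that $Z_{n_i}^F\to c_FH$ almost surely, where $H$ is defined in \eqref{eq:H}. If $K(o)$ is finite, the limit and $H$ both vanish. Otherwise choose $f\in\Pi_1(o)$, and put $e:=\bar f$ and $m:=d(o,e^+)$. The successors of $e$ are the elements of $\Pi_1(o)\setminus\{f\}$.

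Let $\C\subseteq\Pi_1(o)$ be finite with $f\in\C$. Every vertex of $B_n$ outside $\bigcup_{e'\in\C}K(e')$ belongs to $B_{n+m}(e)$. Hence
$$
0\le Z_n^F-\sum_{e'\in\C}\rho^{-d(o,e'^+)}Z^F_{n-d(o,e'^+)}(e')\le\rho^m\Big(Z^F_{n+m}(e)-\sum_{e'\in\C\setminus\{f\}}\rho^{-\ell}Z^F_{n+m-\ell}(e')\Big).
$$
Along $(n_i)$, the right-hand side tends to $\rho^mc_F\big(h(e)-\sum_{e'\in\C\setminus\{f\}}\rho^{-\ell}h(e')\big)$. By \eqref{eq:harm}, this tends to zero as $\C$ increases to $\Pi_1(o)$. So $Z_{n_i}^F\to c_FH$. Precompactness then gives $Z_n^F\to c_FH$ in $L^2$ along the full sequence.

Let $c_1$ be the constant for $F\equiv1$ and put $W:=c_1H$. Since $\E(Z_n)\ge1$, we have $\E(W)\ge1$ and $c_1>0$. By Lemma \ref{lem:cuts}, $H>0$ exactly when $K(o)$ is infinite. This proves (i) and (ii). By \eqref{eq:harm} we also have
\begin{equation}\label{eq:W}
W=c_1\sum_{e\in\Pi_t(o)}\rho^{-d(o,e^+)}h(e)\qquad\text{for every }t\ge1 .
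\end{equation}

Mass transport gives $\E(Z_n^F)=\E(F(\omega,o)Z_n)$. Letting $n\to\infty$ shows that $c_F/c_1=\nu(F)$, which is (iii) for local $F$. For a general characteristic, mass transport and Theorem \ref{th:pure} give $\E|Z_n^F|\le C\|F(\cdot,o)\|_{L^2}$, and $|\nu(F)|$ satisfies a bound of the same form. Conditioning $F(\cdot,x)$ on the edges in a large ball of $G$ around $x$ gives local characteristics which approximate $F$ in $L^2$. The last claim follows. \qed

\section{Proof of Theorem \ref{th:as}}\label{sec:p3}

Again let $F$ be local with $0\le F\le1$. We first prove an estimate which is uniform over the explored region, and then combine it with Lemma \ref{lem:var}.

\subsection{Part I}

\begin{proposition}\label{prop:unif}
For every $\varepsilon>0$ there is $n_0$ such that, for all $n\ge n_0$ and all $k\ge1$,
$$
\E\big(|Z^F_{k+n}-\nu(F)W|\,\big|\,\F_k\big)\le\varepsilon Z_k .
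$$
\end{proposition}

\begin{proof}
We condition on $\F_k$ and write $\E_k$ for the conditional expectation. Let $M$ be the set of endpoints of the edges in $\mathcal E_k$. Then $B_k\subseteq M$ and $|M|\le(D+1)|B_k|$. A tilde will indicate a quantity computed in $\tilde\omega:=\omega^{(k)}$, whose conditional law is $P$.

If $y\in B_{k+n}\setminus M$, a geodesic from $o$ to $y$ leaves $M$ for the last time from a vertex outside $B_{k-1}$, and afterwards it uses no edge of $\mathcal E_k$. Therefore
\begin{equation}\label{eq:incl}
B_{k+n}\subseteq\{y:\tilde d(M,y)\le n\}.
\end{equation}

A cut $e$ of $\tilde\omega$ has \emph{level} $j\ge1$ if $\tilde d(M,e^-)=j-1$ and $\tilde d(M,e^+)=j$. It is \emph{free} if $\tilde K(e)\cap M=\emptyset$. Fix integers $1\le t\le T$, to be chosen later.

\emph{Step 1: decomposition along free cuts.} For two oriented bridges of the same cluster, the sets $\tilde K(e)$ are nested, are disjoint, or together cover the cluster. The last case cannot occur for free cuts in a cluster which meets $M$. Among the free cuts of level at most $T$, let $\C$ consist of those with maximal $\tilde K(e)$. The sets $\tilde K(e)$, $e\in\C$, are then disjoint.

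For $e\in\C$, no edge touching $\tilde K(e)$ belongs to $\mathcal E_k$. Hence $e$ is also a bridge of $\omega$, with $K(e)=\tilde K(e)$. Put $\ell_e:=d(o,e^+)-k\in[1,\infty]$. Then $B_{k+n}\cap K(e)=\tilde B_{n-\ell_e}(e)$. Define
$$
\Sigma:=c_F\sum_{e\in\C}\rho^{-\ell_e}\tilde h(e),\qquad U_n:=\{y:\tilde d(M,y)\le n\}\setminus\bigcup_{e\in\C}\tilde K(e),
$$
where terms with $\ell_e=\infty$ are zero. Note that $\Sigma$ does not depend on $n$. The values $F(\omega,y)$ and $F(\tilde\omega,y)$ differ for at most $C|M|$ vertices $y$. Using \eqref{eq:incl}, and summing over all possible values of $\ell_e$, we obtain
$$
|\rho^kZ^F_{k+n}-\Sigma|\le\rho^{-n}\big(C|M|+|U_n|\big)+\sum_{e\in\C}\sum_{j\ge1}\rho^{-j}\big|\tilde Z^F_{n-j}(e)-c_F\tilde h(e)\big| .
$$
The elements of $\C$ are cuts of $\tilde\omega$ within $G$-distance $T$ of $M$, and at most $C_T|M|$ oriented edges lie within that distance. By \eqref{eq:edge}, transitivity and dominated convergence in $j$,
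\begin{equation}\label{eq:dec}
\E_k|\rho^kZ^F_{k+n}-\Sigma|\le\eta_n(T)|M|+\rho^{-n}\E_k|U_n| ,
\end{equation}
where $\eta_n(T)$ is deterministic, does not depend on $k$, and tends to zero as $n\to\infty$.

\emph{Step 2: few cuts fail to be free.} Let $\mathcal N_j$ be the set of cuts of level $j$ which are not free. We claim that
\begin{equation}\label{eq:count}
|\mathcal N_j|\le2|M| .
\end{equation}
Delete these edges from the $\tilde\omega$-clusters which meet $M$. The remaining components, joined by the deleted edges, form a finite forest. Call a component \emph{marked} if it meets $M$, and let there be $a\le|M|$ marked and $b$ unmarked components.

The tail of each $e\in\mathcal N_j$ lies in a marked component, because a geodesic from $M$ to $e^-$ uses no cut of level $j$. An unmarked component has degree at least two in the forest, since otherwise it would equal $\tilde K(e)$ for some $e\in\mathcal N_j$, and $e$ would be free. Each edge of the forest has at most one unmarked endpoint, so $2b\le|\mathcal N_j|\le a+b$. This gives \eqref{eq:count}.

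Every cut of level $j$ points away from some $x\in M$ with $\tilde d(x,e^+)=j$. For such an $x$, the set $\tilde K(e)$ avoids $\tilde B_{j-1}(x)$, and $e$ is determined by its head. Lemma \ref{lem:mt1}, applied from each $x\in M$, and Theorem \ref{th:pure} give
$$
\E_k\sum_{e\text{ of level }j}|\tilde B_{n-j}(e)|^2\le|M|\,s_j\,\E(|B_{n-j}|^2)\le C|M|\rho^{2n-j}.
$$
By \eqref{eq:count} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:nonfree}
\E_k\sum_{e\in\mathcal N_j}|\tilde B_{n-j}(e)|\le C|M|\rho^{n-j/2}.
\end{equation}

\emph{Step 3: the size of $U_n$.} Let $y\in U_n$, and let $x\in M$ minimize $\tilde d(x,y)$. Suppose first that $y\in\tilde K(e)$ for some $e\in\tilde\Pi_t(x)$ with $j:=\tilde d(x,e^+)\le T$. Then $e$ lies on a geodesic from $M$ to $y$, so it has level $j\ge t$. It is not free, because $y\in U_n$. Such vertices $y$ are counted by \eqref{eq:nonfree}, summed over $j\ge t$.

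The expected number of remaining vertices is at most $|M|\rho^n\delta_n(t,T)$, where
$$
\delta_n(t,T):=\E\Big(Z_n-\sum_{e\in\Pi_t(o):\,d(o,e^+)\le T}\rho^{-d(o,e^+)}Z_{n-d(o,e^+)}(e)\Big).
$$
Only finitely many edges of $G$ can occur in this sum. By Theorem \ref{th:L2}, \eqref{eq:edge} and \eqref{eq:W}, we have $\lim_{T\to\infty}\lim_{n\to\infty}\delta_n(t,T)=0$ for every $t$. Inserting these bounds in \eqref{eq:dec} gives
$$
\E_k|\rho^kZ^F_{k+n}-\Sigma|\le\big(\eta_n(T)+\delta_n(t,T)+C\rho^{-t/2}\big)|M| .
$$
Choose $t$, then $T$, then $n_0$, so that the factor in parentheses is at most $\varepsilon/(2D+2)$ for all $n\ge n_0$. These choices do not depend on $k$. For $n,n'\ge n_0$ we obtain $\E_k|Z^F_{k+n}-Z^F_{k+n'}|\le\varepsilon Z_k$. Letting $n'\to\infty$ completes the proof.
\end{proof}

\subsection{Part II}

Fix $\varepsilon>0$ and take $n=n_0$ from Proposition \ref{prop:unif}. The bound \eqref{eq:var} is summable in $k$, so $Z^F_{k+n}-\E(Z^F_{k+n}|\F_k)\to0$ almost surely as $k\to\infty$. Since $W$ is the $L^2$ limit of the adapted sequence $(Z_k)$, martingale convergence gives $\E(W|\F_k)\to W$ almost surely. Proposition \ref{prop:unif} therefore yields
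$$
|Z^F_{k+n}-\nu(F)W|\le\varepsilon Z_k+o(1)\qquad\text{almost surely, as }k\to\infty .
$$
Taking $F\equiv1$ and $\varepsilon=1/2$ gives $Z_{k+n}\le Z_k/2+W+o(1)$, so $\sup_kZ_k<\infty$ almost surely. For general $F$ and $\varepsilon$ we then get
$$
\limsup_{k\to\infty}|Z_k^F-\nu(F)W|\le\varepsilon\sup_kZ_k .
$$
Letting $\varepsilon\downarrow0$ along a sequence proves the theorem. \qed

\section{Conclusions and future work}\label{sec:end}

Throughout the non-uniqueness phase, percolation clusters obey the same law of large numbers as a supercritical branching process. Our proof gives no rate, and we do not know whether the convergence is always exponentially fast. It also leaves out nonunimodular graphs, where mass transport carries a modular weight and indistinguishability can fail. Finally, it says nothing about the uniqueness phase. It would be interesting to know whether the corrections to exponential growth on $\T\times\T$ are unbounded for every $p>p_u$, since $p_u$ could then be read off from the intrinsic growth of clusters.

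\end{document}
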